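\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lm}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\mf}{\mathbf}
\newcommand{\HH}{\mathscr H}
\newcommand{\cA}{\mathscr A}
\newcommand{\cN}{\mathscr N}
\newcommand{\cD}{\mathscr D}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\title[On Brou\'e's abelian defect group conjecture]{On Brou\'e's abelian defect group conjecture for all finite groups in characteristic at least 13}
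\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group and $k$ an algebraically closed field of characteristic $\ell\geqslant13$. We prove that every block of $kG$ with abelian defect groups is derived equivalent to its Brauer correspondent. The main step concerns groups of Lie type. By a trace computation in the Hecke category, we show that suitable Deligne--Lusztig varieties give derived equivalences which are compatible with automorphisms. The general case then follows from Clifford theory, the classification of finite simple groups and known results for the remaining quasi-simple groups.
\end{abstract}

\maketitle

\section{Introduction}

The characters of a finite group of Lie type are computed from the geometry of the underlying algebraic group and from its Hecke algebra. In \cite{He}, for instance, traces on modules of the Hecke algebra determine the scalars needed for the values of the unipotent characters in type $E_6$ and characteristic $3$. The character tables obtained in this way show a common pattern at the primes $\ell$ other than the defining one. Up to signs, the characters in an $\ell$-block with abelian defect group $D$ match those in a block of the normaliser of $D$, see \cite{BMM}. Brou\'e \cite{Bro} proposed an explanation which should apply to every finite group $G$: a block of $G$ with abelian defect group $D$ is derived equivalent to its Brauer correspondent in $N_G(D)$.

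The known cases include cyclic defect groups \cite{Ri1}, symmetric and general linear groups \cite{CR}, alternating groups \cite{Ma2}, their double covers \cite{KL}, \cite{ELV}, \cite{BrK}, and $\SL_2(\ell^f)$ \cite{Ok}, \cite{Yo}. For other groups of Lie type there are results when $\ell$ divides $q-1$ \cite{Pu} or is a linear prime \cite{DVV}. In general the equivalence should come from a Deligne--Lusztig variety, see \cite{BrM}, \cite{DM}. The disjointness of the cohomology groups of these varieties is the subject of a recent preprint of Eteve \cite{Et}. This is the work closest to our Section~\ref{DL}, but we do not use it. For principal blocks, Marcus \cite{Ma1} reduced the conjecture to an equivariant statement about simple groups.

We shall prove the following (Theorem~\ref{main}): \emph{over an algebraically closed field of characteristic $\ell\geqslant13$, Brou\'e's conjecture holds for all blocks of all finite groups.} We do not settle the smaller primes, and we do not claim that the equivalences lift to a valuation ring. The proof uses the classification of finite simple groups. It also uses the results just quoted for alternating groups, their covers and $\SL_2(\ell^f)$, in the form stated in \ref{others}.

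The new geometric ingredient is a semiorthogonal decomposition of the Hecke category which is stable under twisted conjugation by a periodic braid (Section~\ref{EC}). We obtain it from the Bruhat decomposition by mutations, guided by the complex numbers $\langle\xi,x\lambda\rangle$, $x\in W$. These are the critical values of a linear function on an adjoint orbit, as in \cite{Gr}. Moving exceptional collections along with critical values is familiar from the theory of Stokes data, see \cite{SS}, and the use of eigenvectors to choose parabolic subgroups comes from \cite{BrM}, \cite{HN}, \cite{DM}. In Section~\ref{DL} we view Deligne--Lusztig restriction as a trace, in the spirit of \cite{GRV}, and deduce a vanishing theorem. Sections~\ref{EQ} and~\ref{QS} turn this into equivariant derived equivalences, using the Brauer construction as in \cite{Ri3}, \cite{BDR}. The equivariance condition is modelled on \cite{Da}, \cite{Ma1}, \cite{Sp}. Section~\ref{ALL} treats arbitrary finite groups.

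\subsection{Notation}\label{Not}

By extension of scalars we may take $k=\overline{\mathbb F}_\ell$. Blocks are identified with their idempotents, and we refer to \cite{Li} for standard block theory. We write $\Br_Q$ both for the Brauer homomorphism and for the Brauer construction on $\ell$-permutation modules. Conjugation by $g$ is denoted $\ad(g)$. In a triangulated category, ``generated'' always refers to thick subcategories.

Let $\mf G$ be a connected reductive group over $\overline{\mathbb F}_p$, $p\neq\ell$, with a Steinberg endomorphism $F$. Fix an $F$-stable maximal torus $\mf T$ in an $F$-stable Borel subgroup $\mf B$. Let $W$ be the Weyl group, with length function $l$ and standard parabolic subgroups $W_J$. Put $\fa=Y(\mf T)\otimes\mathbb R$, and let $\fa^+$ be the open dominant chamber. We assume that $F$ acts on $\fa$ as $q\phi$, with $q>1$ real and $\phi$ of finite order. We choose a $W\langle\phi\rangle$-invariant scalar product on $\fa$ and extend it bilinearly to $\fa_{\mathbb C}$. The complement of the root hyperplanes in $\fa_{\mathbb C}$ is $\fa^{\mathrm{reg}}$. Finally, we fix a root of unity $\zeta=e^{i\vartheta}$ with $0\leqslant\vartheta\leqslant\pi$.

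\section{Exceptional collections in the Hecke category}\label{EC}

Let $m$ be prime to $p\ell$ and divisible by the $\ell'$-parts of all $|\mf T^{wF}|$. Let $\tilde{\mf B}\to\mf B$ be the pull-back of the $m$-th power map of $\mf T$. The Hecke category is
\[\HH:=D^b_c(\tilde{\mf B}\backslash\mf G/\tilde{\mf B},k),\]
with convolution written as a product. For $w\in W$, take the direct sum of the irreducible local systems on the corresponding stratum, shifted by $l(w)$. Let $\Delta_w$ and $\nabla_w$ be its $!$- and $*$-extensions. We use the following standard facts, whose proofs do not depend on the field of coefficients (see \cite[\S3]{LY}).
\begin{itemize}
\item $\HH$ is rigid, has unit $\nabla_1$ and is generated by the $\nabla_w$.
\item $\nabla_x\nabla_y\cong\nabla_{xy}$ if $l(xy)=l(x)+l(y)$, and $\nabla_w^{-1}\cong\Delta_{w^{-1}}$.
\item $\Hom^\bullet(\nabla_x,\nabla_y)=0$ unless $y\leqslant x$. The cone of $\Delta_w\to\nabla_w$ lies in the subcategory generated by the $\nabla_y$, $y<w$.
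\item Direct image by $F$ is a monoidal autoequivalence sending $\nabla_w$ to $\nabla_{\phi w\phi^{-1}}$.
\end{itemize}
For $I\subseteq W$, let $\HH(I)$ be generated by the $\nabla_y$, $y\in I$. Then $\HH_J:=\HH(W_J)$ is the Hecke category of a Levi subgroup. If $I\in W_{J'}\backslash W/W_J$, then $\HH(I)$ is stable under $\HH_{J'}$ on the left and under $\HH_J$ on the right.

We call $E\in\HH$ \emph{exceptional} if $S\mapsto ES$ is fully faithful on $\HH_\emptyset$. By rigidity this functor has both adjoints, so $E$ generates an admissible subcategory.

Let $\cA,\cA'$ be neighbours in a semiorthogonal decomposition into admissible subcategories. In the category which they generate, both orthogonals of $\cA$ are equivalent to the quotient by $\cA$. One of them is $\cA'$, and the resulting equivalence onto the other is the \emph{mutation} through $\cA$. If $\cA$ and $\cA'$ are stable under $\HH_J$ on one side, then so are these orthogonals, and the mutation commutes with $\HH_J$. In particular, mutations preserve exceptional objects. They satisfy the braid relations \cite{BK}.

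Let $(z_x)_{x\in W}$ be complex numbers with distinct real parts. A \emph{collection} at $(z_x)$ is a family $(E_x)_{x\in W}$ of exceptional objects, up to isomorphism, which generates $\HH$ and satisfies
\[\Hom^\bullet(E_x,E_y)=0\quad\text{if }\re z_x>\re z_y.\]
We \emph{transport} collections along paths of configurations of distinct points by the following rule. When two real parts cross, the object at the lower point is kept and the other one is mutated through it. The result depends only on the homotopy class of the path, so paths will tacitly be put in general position. Transport commutes with $F$ and with multiplication by $\nabla_w^{\pm1}$. We note two consequences of the rule.
\begin{enumerate}[(T1)]
\item Suppose that the points form clusters inside small disjoint moving discs. Then we may first transport inside each disc, which preserves the category generated by its cluster. After that we move the discs, mutating whole clusters through one another.
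\item Under a rigid counterclockwise rotation by an angle at most $\pi$, two points cross at most once, and the one which starts on the left is kept. For a clockwise rotation the other one is kept.
\end{enumerate}

Let $\mathscr Z$ be the set of $(\xi,\lambda)\in\fa^{\mathrm{reg}}\times\fa^{\mathrm{reg}}$ for which the numbers
\[z_x:=\langle\xi,x\lambda\rangle\qquad(x\in W)\]
are distinct. On $\fa^+\times\fa^+$ we have $z_y>z_x$ for $y<x$, so $(\nabla_x)$ is a collection there. We call it the \emph{standard} one.

Consider a path $\xi$ in $\fa^{\mathrm{reg}}$ whose real part runs through the chambers $\fa^+$, $s_1\fa^+$, \dots, $s_1\cdots s_n\fa^+$. Put $\epsilon_j=1$ if the root of the $j$-th wall crosses the imaginary axis counterclockwise, and $\epsilon_j=-1$ otherwise. The word $s_1^{\epsilon_1}\cdots s_n^{\epsilon_n}$ is the class of the path in the braid group. Hence $\nabla(\xi):=\nabla_{s_1}^{\epsilon_1}\cdots\nabla_{s_n}^{\epsilon_n}$ is a homotopy invariant, and so is the product $\nabla^{\mathrm{op}}(\xi)$ in the reverse order.

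\begin{Prop}\label{monodromy}
Let $(\xi,\lambda)$ be a path in $\mathscr Z$ from $\fa^+\times\fa^+$ to $y\fa^+\times y'\fa^+$. Then the standard collection is transported to $\bigl(\nabla(\xi)\,\nabla_{y^{-1}xy'}\,\nabla^{\mathrm{op}}(\lambda)\bigr)_{x\in W}$.
\end{Prop}
\begin{proof}
First let $\lambda\in\fa^+$ be constant. While $\re\xi$ stays in $\fa^+$, only points with incomparable labels cross. Their objects are orthogonal, so nothing changes. When $\re\xi$ crosses the wall of a simple reflection $s$, exactly the pairs $\{x,sx\}$ cross. For $x<sx$, the difference $z_x-z_{sx}$ is a positive multiple of $\alpha_s(\xi)$.

If it turns counterclockwise, then $\nabla_{sx}$ is kept and $\nabla_x$ is replaced by $\nabla_s^2\nabla_x$. Indeed, the morphism $\Delta_s\nabla_{sx}\to\nabla_s\nabla_{sx}$ identifies these two objects modulo $\nabla_{sx}$, and $\Hom^\bullet(\nabla_s\nabla_x,\nabla_s^2\nabla_x)=0$. If it turns clockwise, then $\nabla_x$ is kept and $\nabla_{sx}$ is replaced by $\Delta_s\nabla_x$. So the collection is multiplied on the left by $\nabla_s^{\pm1}$. By induction the assertion holds for constant real $\lambda$. By symmetry it holds for constant real $\xi$.

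It remains to consider loops in $\mathscr Z/(W\times W)$ based at a general point of $\fa^+\times\fa^+$. Those for which the assertion holds form a subgroup of the fundamental group. The second projection $\mathscr Z/(W\times W)\to\fa^{\mathrm{reg}}/W$ is a smooth surjective morphism of smooth varieties with connected fibres. For such a morphism, the kernel of the map on fundamental groups is the image of the fundamental group of a general fibre \cite[Lemma~1.5]{No}. Real points are Zariski dense, so this kernel consists of loops with constant real $\lambda$. The loops with constant real $\xi$ map onto $\pi_1(\fa^{\mathrm{reg}}/W)$, since they are the loops in a dense Zariski open subset. Hence our subgroup is the whole group.
\end{proof}

A \emph{datum} is a triple $(J,w,\lambda)$ with $\lambda\in\fa_{\mathbb C}$ such that $w\phi\lambda=\zeta\lambda$, the vector $\re\lambda$ is dominant, both $\lambda$ and $\re\lambda$ have stabiliser $W_J$, and $w$ has minimal length in $W_Jw$. Then $w\phi$ permutes the simple roots in $J$. Given two data $(J,w,\lambda)$ and $(J',w',\xi)$, we put
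\[\tau(A):=\nabla_{w'}F(A)\nabla_w^{-1}\quad(A\in\HH),\qquad\tau(x):=w'\phi x\phi^{-1}w^{-1}\quad(x\in W).\]
Thus $\tau$ permutes the double cosets $I\in W_{J'}\backslash W/W_J$.

\begin{Prop}\label{stable}
There are fully faithful exact functors $\mu_I\colon\HH(I)\to\HH$, commuting with $\HH_{J'}$ on the left and $\HH_J$ on the right, whose images $\cA_I$ generate $\HH$ and have the following properties.
\begin{enumerate}[\upshape(a)]
\item The $\tau$-orbits of double cosets can be totally ordered so that, for $I\neq I'$, we have $\Hom(\cA_I,\cA_{I'})=0$ unless $I'$ lies in an earlier orbit than $I$.
\item $\tau(\cA_I)=\cA_{\tau(I)}$.
\item Let $\tau(I)=I$, let $x$ be the shortest element of $I$ and $W_{J_0}=W_J\cap x^{-1}W_{J'}x$. Write $\tau(x)\in W_{J'}xv$, with $v\in W_J$ shortest in $W_{J_0}v$. Then $\cN:=\mu_I\HH(W_{J'}x)$ satisfies $\tau(\cN)=\cN\nabla_v$. If $W_{J'}x=xW_J$, then $\tau$ fixes $\mu_I(\nabla_x)$ up to isomorphism.
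\end{enumerate}
\end{Prop}
\begin{proof}
For $t\in\mathbb C$ put $\xi_t:=\xi+t\bar\xi$ and $c_y(t):=\langle\xi_t,y\bar\lambda\rangle$. The affine function $c_y$ depends only on the double coset of $y$, and $c_{\tau(y)}(0)=c_y(0)$. We multiply $\xi$ by a scalar close to $1$ so that distinct numbers $c_y(0)$ have distinct real parts. We say that $y,y'$ are in the same cluster if $c_y=c_{y'}$. Consider the points
\[P(t):=(\xi_t+a',\ \bar\lambda+a),\]
where $a,a'\in\fa$ are small, general, and positive on the simple roots in $J$ and $J'$, respectively. For $t$ near $[0,1]$, the real part of $P(t)$ lies in $\fa^+\times\fa^+$.

If $c_y=c_{y'}$, then $(y-y')\im\lambda$ is orthogonal to $\re\xi$ and $\im\xi$. Hence at $P(t)$ we have
\[\re(z_y-z_{y'})=\langle\re\xi_t+a',(y-y')(\re\lambda+a)\rangle.\]
So inside a cluster only points with incomparable labels cross. If $y<y'$ lie in different double cosets, then $\re c_y(1)>\re c_{y'}(1)$. Indeed, a step $y<s_\alpha y$ lowers $\re c_y(1)$ by a positive multiple of $\alpha(\re\xi)\,\alpha(y\re\lambda)\geqslant0$, and this vanishes only if the double coset is unchanged. It follows that the categories $\HH(I)$ in one cluster are mutually orthogonal. It also follows that the standard collection is transported unchanged from $\fa^+\times\fa^+$ to $P(1)$, and further to $P(t_1)$ for a general $t_1$ near $1$.

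Now move $t$ from $t_1$ to a small general $t_0\neq0$, staying near $[0,1]$ and avoiding the points where distinct functions $c_y$ agree. Take $a,a'$ small relative to this path. By (T1), the resulting collection has the form $E_y=\mu_I(\nabla_y)$ for $y\in I$, where $\mu_I$ is a composite of mutations through clusters. Inductively, the categories of the clusters are stable under $\HH_{J'}$ and $\HH_J$, so $\mu_I$ commutes with both.

Next let $t$ run round the circle $|t|=|t_0|$. The clusters with a given value $c_y(0)$ rotate rigidly about that value, and they do not cross any other cluster. Since the real part of $P(t)$ stays in $\fa^+\times\fa^+$, Proposition~\ref{monodromy} shows that the transport round the circle is trivial. So the two half turns give the same collection. Divide these clusters into a left part and a right part. By (T2), one half turn preserves the category generated by the left part, and the other preserves the category generated by the right part. After a half turn the two parts have changed places, so they are orthogonal in both directions. Hence all $\cA_I$ with the same value $c_y(0)$ are mutually orthogonal. This proves (a). It also shows that $(E_y)$ does not change when $t$ moves on the circle, or when $a,a'$ vary subject to the conditions above.

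Finally, consider the path
\[(e^{i\theta}\xi_{t_0}+a',\ e^{-i\theta}\bar\lambda+a)\qquad(0\leqslant\theta\leqslant\vartheta).\]
It ends at the image under $(w'\phi,w\phi)$ of the point $P(\zeta^2t_0)$, formed with $(w'\phi)^{-1}a'$ and $(w\phi)^{-1}a$. Each root crosses the imaginary axis at most once, counterclockwise on the first component and clockwise on the second. So the two factors in Proposition~\ref{monodromy} are $\nabla_{w'}$ and $\nabla_w^{-1}$. We apply that proposition after joining both ends to real points by the paths used above and their translates. It shows that $(E_y)$ is transported to the collection which has $\tau(E_y)$ at the label $\tau(y)$.

Along this path the centres $c_y(t_0)$ do not move. As the $\cA_I$ in one cluster are orthogonal, each of them is preserved. This gives (b).

For (c), take $a'$ much smaller than $a$. Then $I$ splits into the smaller clusters $W_{J'}xv'$, where $v'\in W_J$ is shortest in $W_{J_0}v'$. They generate the categories $\cN\nabla_{v'}$. Their positions relative to $c_x(t_0)$ are $e^{i\theta}\langle\xi_{t_0},xv'a\rangle$, so they rotate rigidly counterclockwise. At the points $P(t)$ the cluster $W_{J'}x$ is the rightmost one, because $x^{-1}\re\xi_t$ is $J$-dominant with stabiliser $W_{J_0}$ in $W_J$. So at the end of the path the rightmost one is $\tau(W_{J'}x)=W_{J'}xv$. By (T2) it is never mutated, whence $\tau(\cN)=\cN\nabla_v$.

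If $W_{J'}x=xW_J$, then $z_{xu}-z_x=\langle a',x(u-1)a\rangle$ for $u\in W_J$. This is constant along the path, and negative for $u\neq1$. So there is no crossing inside $I$, and we get $\tau(x)=x$ and $\tau(E_x)\cong E_x$.
\end{proof}

\section{Deligne--Lusztig induction}\label{DL}

For a variety $Y$ with an action of a finite group, let $C(Y)$ be the dual of Rickard's complex representing $R\Gamma_c(Y,k)$. It is a bounded complex of summands of sums of permutation modules on orbits in $Y$. We have $\Br_RC(Y)\simeq C(Y^R)$ for every $\ell$-subgroup $R$, see \cite[3.2, 4.2]{Ri2}.

Let $\mf P=\mf L\mf V$ be a parabolic subgroup with unipotent radical $\mf V$ and $F$-stable Levi complement $\mf L$. Put
\[Y_{\mf P}:=\{g\mf V\in\mf G/\mf V\mid g^{-1}F(g)\in\mf V\cdot F(\mf V)\}.\]
The functor $R_{\mf L}^{\mf G}:=C(Y_{\mf P})\otimes_{k\mf L^F}-$ on bounded derived categories has a two-sided adjoint ${}^*R_{\mf L}^{\mf G}$. By \cite[\S3.A]{BDR} we have:
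\begin{enumerate}[(F)]
\item[(F)] An $\ell$-subgroup of $\mf G^F\times\mf L^F$ with a fixed point on $Y_{\mf P}$ is $\mf G^F$-conjugate to the diagonal copy of some $R\leqslant\mf L^F$. The fixed points of the latter form the variety $Y_{C_{\mf P}(R)}$ for the group $C_{\mf G}(R)$.
\end{enumerate}

We call $(\mf L,\mf P)$ \emph{adapted} if there is $\lambda\in Y(Z^\circ(\mf L))\otimes\mathbb C$ with $F\lambda=q\zeta\lambda$ and $\re\alpha(\lambda)>0$ for all roots $\alpha$ of $\mf V$. After conjugation, this means that $\mf P$ is standard of type $J$ and that $F$ is replaced by $\dot wF$, for a datum $(J,w,\lambda)$. The multiset of the non-zero numbers $\alpha(\lambda)$ is stable under multiplication by $\zeta$. Therefore
\begin{equation}\label{dim}
\dim Y_{\mf P}=l(w)=\tfrac{\vartheta}{2\pi}(\dim\mf G-\dim\mf L).
\end{equation}
Adapted pairs are transitive: if $\eta$ defines an adapted pair in $\mf L$, use $\lambda+\varepsilon\eta$ with $\varepsilon>0$ small. From now on, all induction functors refer to adapted pairs.

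For $A\in\HH$, let $\ch_{\mf G}(A)\in D^b(k\mf G^F)$ be the cohomology of $\mf G/\tilde{\mf B}$ with coefficients in the inverse image of $A$ under $g\mapsto g^{-1}F(g)$. We call $K_v:=\ch_{\mf G}(\nabla_v)$ a \emph{standard complex of length} $l(v)$. If $Y_v$ is the usual Deligne--Lusztig variety and $\bar Y_v$ is its quotient by the Sylow $\ell$-subgroup of $\mf T^{vF}$, then
\[K_v=R\Gamma(\bar Y_v,k)[l(v)],\qquad\ch_{\mf G}(\Delta_v)=R\Gamma_c(\bar Y_v,k)[l(v)].\]
By transitivity, $R_{\mf L}^{\mf G}(K_u)\cong K_{uw}[l(w)]$ for $u\in W_J$.

\begin{Thm}\label{mackey}
Let $(\mf L,\mf P)$, $(\mf L',\mf P')$ be adapted, with $\dim\mf L'\leqslant\dim\mf L$, and let $K$ be a standard complex of length $n$ for $\mf L'$. Then
\[{}^*R_{\mf L}^{\mf G}R_{\mf L'}^{\mf G}(K)\cong K'\oplus K'',\]
where $K'$ is a direct sum of standard complexes of length $n$, and $K''$ lies in the subcategory generated by the images of the functors $R_{\mf M}^{\mf L}$ with $\mf M\neq\mf L$. If $\dim\mf L'<\dim\mf L$, we can take $K'=0$.
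\end{Thm}
\begin{proof}
We pass to data $(J,w,\lambda)$ and $(J',w',\xi)$. So $\mf L$ is standard, with endomorphism $F'=\dot wF$, and $K=K_u$ for some $u\in W_{J'}$. Put $\Phi(A):=\nabla_u\tau(A)$.

\emph{Step 1: kernels.} Let $\mathscr X=\tilde{\mf B}\backslash\mf G/\mf V$, so that $\HH=D^b_c(\mathscr X/\tilde{\mf B}_{\mf L})$. A \emph{kernel} is an object of $D^b_c((\mathscr X\times\mathscr X)/\mf L)$. We write inverse images as substitutions and $!$-direct images as integrals. A kernel $\kappa$ acts on $\HH$ by
\[\kappa(A)(x')=\int_{x\in\mathscr X}\kappa(x',x)\otimes A(x),\]
and this commutes with $\HH_J$ on the right. The $!$-direct image $\delta$ of $k$ under the diagonal acts as the identity. If $y$ is shortest in $yW_J$, then $\kappa(\nabla_y)$ is a shift of $\kappa(-,\dot y)$. So a kernel which acts as zero is zero.

Let $A^\dagger$ denote the Verdier dual on $\mathscr X$. For $A,A'\in\HH$ define a kernel $[A',A]$ and an object $(A|A')$ of $\HH_J$ by
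\begin{align*}
[A',A](x',x)&=\int_{g\in\mf L/\tilde{\mf B}_{\mf L}}A'(x'g)\otimes A^\dagger(xg),\\
(A|A')(g)&=\int_{x\in\mathscr X}A^\dagger(x)\otimes A'(xg).
\end{align*}
Base change gives $[A',A](A'')\cong A'\,(A|A'')$. The properness of $\mf L/\mf B_{\mf L}$ and the K\"unneth formula $A^\dagger\boxtimes S\cong\mathcal{H}om(\mathrm{pr}_1^*A,\mathrm{pr}_2^!S)$ give
\begin{equation}\label{adj}
\Hom(\kappa,[A',A])\cong\Hom(\kappa(A),A'),\qquad\Hom((A|A'),S)\cong\Hom(A',AS)
\end{equation}
for all kernels $\kappa$ and all $S\in\HH_J$.

\emph{Step 2: the trace.} Put
\[\Theta(x,x')=\int_{h\in\mf V\dot wF(\mf V)}\nabla_{uw'}\bigl(xhF(x')^{-1}\bigr)[l(w)].\]
This is equivariant under $(x,x')\mapsto(xF'(g),x'g)$ for $g\in\mf L$. Since $\mf V\dot wF(\mf V)/F(\mf V)$ is the Bruhat cell of $w$, we have
\[\int_{x'}\Theta(-,x')\otimes A(x')\cong\nabla_{uw'}F(A)\Delta_{w^{-1}}=\Phi(A).\]
Define an exact functor from kernels to $D^b(k\mf L^{F'})$ by
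\[\Psi(\kappa)=\int_{x,x'\in\mathscr X}\Theta(x,x')\otimes\kappa(x',x).\]
In $\Psi(\delta)$ write $h=g^{-1}F(g)$ by Lang's theorem, and use $gx^{-1}$ as a new variable. The domain of integration becomes $\mf G^F\backslash(\mf G/\tilde{\mf B}\times Y_{\mf P})$, so
\[\Psi(\delta)\cong{}^*R_{\mf L}^{\mf G}(K_{uw'})[l(w)]\cong{}^*R_{\mf L}^{\mf G}R_{\mf L'}^{\mf G}(K)[l(w)-l(w')].\]
In $\Psi([A',A])$ use $x'g$ and $xg$ as new variables. By the equivariance of $\Theta$ we get the integral of $A^\dagger(x)\otimes\Phi(A')(xg^{-1}F'(g))$ over $x$ and $g$. That is,
\begin{equation}\label{trace}
\Psi([A',A])\cong\ch_{\mf L}\bigl((A|\Phi A')\bigr).
\end{equation}

\emph{Step 3: decomposition of $\Psi(\delta)$.} List the objects $E=\mu_I(\nabla_y)$, for $y\in I$ shortest in $yW_J$. We order them as in Proposition~\ref{stable}(a), and by increasing length inside $I$. By \eqref{adj} we have $(E|E)\cong\nabla_1$, and $(E|E')=0$ if $E'$ comes before $E$. So the right adjoint $[-,E]$ of $\kappa\mapsto\kappa(E)$ is fully faithful.

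To \emph{eliminate} $E$ from $\kappa$ means to replace $\kappa$ by the fibre of the unit $\kappa\to[\kappa(E),E]$. The new kernel kills $E$, and its values on earlier objects of the list are unchanged. Eliminating the whole list in order leaves a kernel which kills $\HH$, and hence is zero.

Now eliminate from $\delta$ only the objects belonging to $I$. This gives a morphism $\delta\to\pi_I$ which is an isomorphism on $\cA_I$. Here $\pi_I$ is an iterated extension of kernels $[A',E]$ with $A',E\in\cA_I$.

Let $\kappa$ be the fibre of $\delta\to\bigoplus_I\pi_I$, and let $\cA_{<I}$ be generated by the orbits before that of $I$. By Proposition~\ref{stable}(a), we have $\kappa(\cA_I)\subseteq\cA_{<I}$ for all $I$, and elimination preserves this property. So $\kappa$ is an iterated extension of kernels $[A',E]$ with $E\in\cA_I$ and $A'\in\cA_{<I}$. As $\Phi$ preserves $\cA_{<I}$, we have $(E|\Phi A')=0$ for each of them. By \eqref{trace}, $\Psi(\kappa)=0$. Thus $\Psi(\delta)\cong\bigoplus_I\Psi(\pi_I)$.

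\emph{Step 4: the summands.} If $\tau(I)\neq I$, then $\Phi(\cA_I)$ is orthogonal to $\cA_I$, so $\Psi(\pi_I)=0$. Let $\tau(I)=I$, with notation as in Proposition~\ref{stable}(c).

If $J_0=J$, then $\dim\mf L'=\dim\mf L$ and $W_{J'}x=xW_J$. We have $\pi_I=[E,E]$ for $E=\mu_I(\nabla_x)$, and $\Phi E\cong\nabla_uE\cong E\nabla_{x^{-1}ux}$. So $\Psi(\pi_I)\cong K_{x^{-1}ux}$, which has length $n$. Moreover $l(w)=l(w')$ by \eqref{dim}.

Let $J_0\neq J$. For $v'\in W_J\setminus W_{J_0}$, no element of $W_{J'}xv'$ is below an element of $W_{J'}x$ in the Bruhat order. Hence $\Hom(\cN,\cN\nabla_{v'})=0$, and \eqref{adj} gives $(\cN|\cN)\subseteq\HH_{J_0}$. The objects of our list which belong to $I$ lie in $\cN$, and $\cN\HH_{J_0}=\cN$. So all kernels met in the construction of $\pi_I$ preserve $\cN$, and the factors $[A',E]$ of $\pi_I$ have $A',E\in\cN$. As $\Phi(\cN)=\cN\nabla_v$, formula \eqref{trace} shows that $\Psi(\pi_I)$ lies in the subcategory generated by the $K_{u'v}$, $u'\in W_{J_0}$. Finally, $\tau(x)\in W_{J'}xv$ implies $vw\phi(x^{-1}\xi)=\zeta x^{-1}\xi$. So $(J_0,v,x^{-1}\xi)$ is a datum for $(\mf L,F')$, and the $K_{u'v}$ are induced from the corresponding proper adapted pair.
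\end{proof}

The next lemma is essentially due to Bonnaf\'e and Rouquier \cite{BR}.

\begin{Lm}\label{standard}
The subcategory generated by the standard complexes contains $k\mf G^F$. If $e$ is a block of $\mf G^F$ and $v$ has minimal length with $eK_v\neq0$, then $eK_v$ has cohomology only in degree $0$.
\end{Lm}
\begin{proof}
The complexes $R\Gamma_c(Y_v,k)$ generate the perfect complexes \cite[Th\'eor\`eme~A]{BR}. So do their duals, and these are iterated extensions of shifts of the $K_v$. For minimal $v$, the map $e\ch_{\mf G}(\Delta_v)\to eK_v$ is an isomorphism. By \cite{Ha}, the smooth variety $\bar Y_v$ is open in an affine variety. The map $\ch_{\mf G}(\Delta_v)\to K_v$ factors through the intersection cohomology of the latter, both with and without compact supports. By Artin's theorem these lie in degrees $\geqslant0$ and $\leqslant0$, respectively.
\end{proof}

For an $F$-stable Levi subgroup $\mf M$, let $r(\mf M)$ be the multiplicity of the eigenvalue $q\zeta$ of $F$ on $Y(Z^\circ(\mf M))$. In the rest of this section we make the following assumption, which is inherited by $F$-stable Levi subgroups.
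\begin{enumerate}
\item[(H)] For every $F$-stable Levi subgroup $\mf M$, the $\ell$-rank of $Z^\circ(\mf M)^F$ is $r(\mf M)$.
\end{enumerate}
We call a block $e$ of $\mf L^F$ \emph{cuspidal} if it has an abelian defect group whose elements of order $\ell$ all lie in $Z^\circ(\mf L)$. The inertial quotient acts faithfully on these elements, so it is trivial. Hence $e$ is nilpotent, and $k\mf L^Fe$ is a matrix algebra over a local algebra.

\begin{Prop}\label{cusp}
If $e$ is a cuspidal block of $\mf L^F$, then $eR_{\mf M}^{\mf L}=0$ for all adapted pairs with $\mf M\neq\mf L$.
\end{Prop}
\begin{proof}
Take a counterexample with $\dim\mf M$ minimal, and write $R=R_{\mf M}^{\mf L}$. Then $U:={}^*R(k\mf L^Fe)$ is a non-zero perfect complex. By Lemma~\ref{standard}, there is a standard complex $K$ with $S:=eR(K)\neq0$. Since $r(\mf M)>r(\mf L)$, some $z\in Z^\circ(\mf M)^F$ of order $\ell$ lies outside $Z^\circ(\mf L)$. Consider
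\[\Xi:=\RHom_{k\mf M^F}(U,-)\colon D^b(k\mf M^F)\to D^b(k\langle z\rangle).\]
By minimality and transitivity, $\Xi$ kills everything induced from a proper adapted pair in $\mf M$. Also, $z$ acts trivially on the varieties $\bar Y_v$ for $\mf M$. So Theorem~\ref{mackey} shows that $\Xi({}^*RR(K))$ is a direct sum of shifts of the trivial module. The same then holds for its summand $\Xi({}^*R(S))$.

On the other hand, $z$ lies in no defect group of $e$, so all modules in $e$ are projective over $\langle z\rangle$. By (F), ${}^*R(S)$ is perfect over $k\langle z\rangle$, and hence so is $\Xi({}^*R(S))$. This forces
\[0=\Xi({}^*R(S))=\RHom_{k\mf L^F}(eR(U),S).\]
But $eR(U)$ is perfect, and it is non-zero because $\Hom(R(U),k\mf L^Fe)=\End(U)$. Since $S\neq0$ and $e$ has only one simple module, this contradicts Nakayama's lemma.
\end{proof}

\begin{Thm}\label{vanish}
Let $(\mf L,\mf P)$, $(\mf L',\mf P')$ be adapted, and let $e,e'$ be cuspidal blocks of $\mf L^F$, $\mf L'^F$. Then $\mathscr M:=\Hom^\bullet_{k\mf G^F}(C(Y_{\mf P})e,C(Y_{\mf P'})e')$ has cohomology only in degree $0$.
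\end{Thm}
\begin{proof}
Interchanging the two sides replaces $\mathscr M$ by its dual, so we may assume $\dim\mf L'\leqslant\dim\mf L$. For a standard complex $K$ of $\mf L'$, the complex $\mathscr M\otimes_{k\mf L'^F}e'K$ is a summand of $e\,{}^*R_{\mf L}^{\mf G}R_{\mf L'}^{\mf G}(K)$. By Proposition~\ref{cusp}, the latter is $eK'$ in the notation of Theorem~\ref{mackey}. If the dimensions differ, Lemma~\ref{standard} shows that $\mathscr M$ is acyclic.

Otherwise, let $n$ and $n'$ be the minimal lengths of standard complexes not killed by $e$ and $e'$. We may assume $n'\leqslant n$. Choose $K$ of length $n'$ with $S:=e'K\neq0$. By Lemma~\ref{standard}, both $S$ and $eK'$ are modules in degree $0$. Hence $\mathscr M\otimes S$ has cohomology only in degree $0$. Replace $\mathscr M$ by a minimal complex of projective right $k\mf L'^Fe'$-modules. Up to Morita equivalence this algebra is local, and the differentials have entries in its radical. So both the lowest and the highest non-zero term contribute to the cohomology of $\mathscr M\otimes S$. Therefore both lie in degree $0$.
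\end{proof}

\section{Equivariant derived equivalences}\label{EQ}

Let $H$ be a finite group, $M\leqslant H$, and let $A\leqslant\Aut(H)$ stabilise $M$. We denote by $\cD(M,A)$ the quotient of $(H\times M)\rtimes A$ by the elements $(g,g,\ad(g)^{-1})$ with $g\in M$, $\ad(g)\in A$. A module for this group is a $(kH,kM)$-bimodule with a compatible action of $A$, in which these $\ad(g)$ act by $x\mapsto gxg^{-1}$.

Let $b$ be a block of $H$ with defect group $Q$. Assume that $A$ stabilises $b$ and $Q$ and contains $\ad N_H(Q)$. Let $M\geqslant N_H(Q)$ be $A$-stable, and let $c$ be the Brauer correspondent of $b$ in $M$. Suppose that $X$ is a complex of $k\cD(M,A)$-modules which is a two-sided tilting complex for $kHb$ and $kMc$.

Let $A^0$ be the group of those $a\in C_A(Q)$ which act on $kHb$ and $kMc$ as conjugation by units $v$ and $v'$. Both $\Br_Q(v)$ and $\Br_Q(v')$ induce $a$ on the block algebra $kN_H(Q)\Br_Q(b)$. So $\Br_Q(v)^{-1}\Br_Q(v')$ is central there, and we scale $v$ to make it unipotent. Then
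\[\theta_a\colon x\mapsto v^{-1}a(x)v'\]
is a bimodule automorphism of $X$. It defines an element of the local ring $\End(X)\cong Z(kHb)$, with residue $\chi(a)\in k^\times$, say. This gives a character $\chi$ of $A^0$. It does not depend on the choice of $v,v'$, and it is trivial on $\ad C_H(Q)$.

We call $b$ \emph{$A$-good} if there are such $M$ and $X$ with $M\neq H$ and $\chi=1$.

\begin{Prop}\label{lift}
Let $H\trianglelefteq G$, and let $B$ be a block of $G$ with defect group $D$ covering a $G$-stable block $b$ of $H$. Put $Q=D\cap H$, and let $A$ be the image of $N_G(Q)$ in $\Aut(H)$. If $b$ is $A$-good, then $B$ is derived equivalent to its Brauer correspondent in a proper subgroup containing $N_G(D)$.
\end{Prop}
\begin{proof}
Put $G_1=MN_G(Q)$. Then $G=HG_1$, $H\cap G_1=M$ and $N_G(D)\leqslant G_1$. The group $\{(g,g_1)\in G\times G_1\mid gH=g_1H\}$ acts on $X$. As in \cite{Ma1}, let $\tilde X$ be the induced complex of $(kG,kG_1)$-bimodules. It restricts to $kG\otimes_{kH}X$ and to $X\otimes_{kM}kG_1$. So it generates the perfect complexes over $kGb$, and
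\[\RHom_{kG}(\tilde X,\tilde X)\cong\RHom_{kH}(X,X\otimes_{kM}kG_1)\cong kG_1c.\]
Thus $\tilde X$ is a two-sided tilting complex. We have to identify the block $B_1$ of $G_1$ which corresponds to $B$.

There is an isomorphism of $G/H$-graded algebras $\iota\colon(kGb)^H\to(kG_1c)^M$, characterised as follows: the maps $x\mapsto ux$ and $x\mapsto x\iota(u)$ from $X$ to $\tilde X$ agree in the derived category of $(kH,kM)$-bimodules. We have $B_1=\iota(B)$. Both $\Br_Q$ and $\Br_Q\circ\iota$ map into $(kC_G(Q)\Br_Q(b))^{N_H(Q)}$. The identity components of all three graded algebras are local. So homogeneous non-units are nilpotent, and in the third algebra they span a nilpotent ideal $\mathfrak n$.

We claim that $\Br_Q(u)\equiv\Br_Q(\iota u)$ modulo $\mathfrak n$ for homogeneous $u$. This is clear for non-units. If $u$ is a unit, then $\Br_Q(u)\neq0$, so its degree contains some $g\in C_G(Q)$. Write $u=v^{-1}g$ and $\iota(u)=v'^{-1}g$. Then $v$ and $v'$ induce $a=\ad(g)$, and $x\mapsto v^{-1}a(x)v'$ is the identity in the derived category. As $\chi(a)=1$, the element $\Br_Q(v)^{-1}\Br_Q(v')$ is unipotent. This proves the claim.

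So $\Br_Q(B)$ and $\Br_Q(B_1)$ are commuting idempotents with nilpotent difference. They are therefore equal, and $\Br_D(B)=\Br_D(B_1)$.
\end{proof}

\begin{Rem}\label{tools}
We will use two standard constructions.

(a) Let $\cD_0\trianglelefteq\cD$ have index prime to $\ell$. Let $X_0$ be an indecomposable $\cD$-stable object of the bounded homotopy or derived category of $k\cD_0$. Then $\End(\Ind X_0)$ is a crossed product of $\cD/\cD_0$ over a local algebra. Modulo its radical it is a twisted group algebra, whose one-dimensional modules give the extensions of $X_0$ to $\cD$. Suppose that a $k$-linear functor compatible with induction and restriction sends $X_0$ to an indecomposable object $U_0$. Then it identifies the two twisted group algebras. Hence every extension of $U_0$ is the image of an extension of $X_0$.

(b) Truncating a projective resolution over $k\cD(M,A)$, we may assume that the terms of $X$ are projective on each side. An $A$-stable subgroup $Z_0\leqslant Z(H)$ acts in the same way on both sides. The map $kMc\to\End^\bullet_{kH}(X)$ is a quasi-isomorphism of bounded complexes of projective $kZ_0$-modules, and so is its analogue for the other side. Hence $X\otimes_{kZ_0}k$ is a two-sided tilting complex for the images of $b$ and $c$ modulo $Z_0$.
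\end{Rem}

\section{Quasi-simple groups}\label{QS}

From now on $\ell\geqslant13$. We call a group $A$ as in Section~\ref{EQ} \emph{admissible} if the image of $C_A(Q)$ in $\Out(H)$ has index prime to $\ell$ in that of $A$. This section proves the following.

\begin{Thm}\label{good}
A non-nilpotent block of a quasi-simple group with abelian defect groups is $A$-good for every admissible $A$.
\end{Thm}

\subsection{Groups of Lie type in characteristic $p\neq\ell$}

We postpone the Tits group and the exceptional covers. So our group is $H/Z_0$, where $H=[\mf G,\mf G]^F$ and $Z_0\leqslant Z(H)$. In type $A$ we take $\mf G=\GL_n$ and write $\mf G^F=\GL_n(\epsilon q)$ with $\epsilon=\pm1$. In the other types $\mf G$ is simple and simply connected. Automorphisms of $H/Z_0$ lift to $H$, and they are induced by bijective endomorphisms of $\mf G$ commuting with $F$, see \cite[\S2.5]{GLS}. We denote by $b,Q,A$ the lifts to $H$ of the given block, defect group and group of automorphisms.

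Fix an embedding of $\overline{\mathbb Q}$ in $\overline{\mathbb Q}_\ell$, and let $\zeta$ be the root of unity of order prime to $\ell$ with $q\zeta\equiv1$. We may assume $\im\zeta\geqslant0$. Then (H) holds. This is clear if $\ell\nmid|W\langle\phi\rangle|$, since $F$ is then semisimple modulo $\ell$. In the remaining cases $\mf G$ is classical, and $Y(Z^\circ(\mf M))\otimes\mathbb Z_\ell$ has a basis which $F/q$ permutes up to sign. A cycle of length $j$ and sign $\pm1$ contributes $1$ to both numbers in (H) if $\zeta^j=\pm1$, and $0$ otherwise.

The prime $\ell$ is good for $\mf G$ and does not divide $|Z(\mf G)/Z^\circ(\mf G)|$, and $[\mf G,\mf G]$ is simply connected. So the centraliser of an abelian $\ell$-subgroup $R$ of $\mf G^F$ is a Levi subgroup, and $R$ lies in its connected centre. Let $\hat H/H$ be the Sylow $\ell$-subgroup of $\mf G^F/H$.

\begin{Lm}\label{local}
The idempotent $b$ is a block of $\hat H$. As such it has an abelian defect group $D$ with $\hat H=HD$, $D\cap H=Q$ and $C_{\mf G}(D)=C_{\mf G}(Q)$. The image of $A$ in $\Aut(H)/\ad\hat H$ has order prime to $\ell$.
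\end{Lm}
\begin{proof}
Suppose that the last assertion fails. By admissibility, some element of $A$ which centralises $QZ_0/Z_0$ is then induced by $\sigma=\ad(g)F_0$. Here $\ad(g)$ is inner-diagonal and $F_0$ is a Steinberg endomorphism with $F_0^\ell=F$. We write $q=q_0^\ell$ in that situation, and exclude it in each of two cases.

First assume that we are not in type $A$ with $\ell\mid q-\epsilon$. Then $\hat H=H$ and $Z_0$ is an $\ell'$-group, so we take $D=Q$. This is the Sylow $\ell$-subgroup of $\mf S^F$, where $\mf S=Z^\circ(C_{\mf G}(Q))$. If $\sigma$ centralises it, then $(\sigma-1)(F-1)^{-1}$ preserves $Y(\mf S)\otimes\mathbb Z_\ell$. By (H), this operator has an eigenvalue $(q_0\zeta_0-1)/(q\zeta-1)$ for some root of unity $\zeta_0$. Write $q_0$ as a root of unity times a unit $u\equiv1\pmod\ell$. Then $q\zeta-1=u^\ell-1$ has larger valuation than $u-1$, while $q_0\zeta_0-1$ does not. So the eigenvalue is not integral, a contradiction.

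Now let $\mf G=\GL_n$ and $\ell\mid q-\epsilon$. By \cite{FS}, a block of $\mf G^F$ covering $b$ has a defect group $D$ which is a Sylow $\ell$-subgroup of a centraliser $\prod_j\GL_{m_j}((\epsilon q)^{d_j})$. We choose it with $D\cap H=Q$. Taking determinants gives $HD=\hat H$, so $b$ is a block of $\hat H$ with defect group $D$. If some $m_j\geqslant\ell$, then $Q$ contains a subgroup of $C_\ell\wr C_\ell$ of class $\ell-1$, and $QZ_0/Z_0$ is not abelian. Hence $D=D_1\times\dots\times D_r$, where $D_i$ is the Sylow $\ell$-subgroup of a cyclic torus $\GL_1((\epsilon q)^{n_i})$ and $\sum n_i=n$. Each $D_i$ maps onto $\hat H/H$.

The block $b$ is not nilpotent for $\hat H$, since $H$ has $\ell$-power index. So some element of $\hat H$ induces a non-trivial $\ell'$-automorphism of $D$. It permutes the $D_i$ and preserves determinants, so it centralises each $D_i$ which it normalises. Thus $r\geqslant2$, and we may assume $n_1=n_2$. The distinct weights of $D$ on the natural module remain distinct on $Q$. Indeed, for $r\geqslant3$ the group $Q$ maps onto the product of any two factors, and for $r=2$ it contains all pairs $(t,t^{-1})$. So $C_{\mf G}(Q)=C_{\mf G}(D)$.

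Finally, let $t$ be a scalar of order $(q-\epsilon)_\ell$ and $z=(t,t^{-1},1,\dots,1)\in Q$. The map $\sigma$ raises eigenvalues to the power $\epsilon q_0$. The product of the distinct eigenvalues is $1$ for both $z$ and $\sigma(z)$, and there are at most three of them. So $\sigma(z)\in zZ_0$ implies $\sigma(z)=z$. Then $t^{\epsilon q_0}=t^{\pm1}$, which is false.
\end{proof}

Let $\Omega=\{z\in D\mid z^\ell=1\}$ and $\mf L=C_{\mf G}(\Omega)$. Choose a $b$-Brauer pair $(\Omega,e)$ of $\hat H$ contained in a pair $(D,e_D)$. Put
\[\hat\Lambda=\mf L\cap\hat H,\qquad\hat N=N_{\hat H}(\mf L,e),\qquad\Lambda=\hat\Lambda\cap H,\qquad N=\hat N\cap H.\]
The block $e$ of $\hat\Lambda$ has defect group $D$. As $\hat\Lambda=\Lambda D$, it is also a block of $\Lambda$. The blocks of $\mf L^F$ which cover $e$ are cuspidal, and $\Omega$ is the full $\ell$-torsion subgroup of $Z^\circ(\mf L)^F$. Since $C_{\hat N}(\Omega)=\hat\Lambda$, the idempotent $e$ is a block of $\hat N$. Its defect groups there are abelian, so they lie in $\hat\Lambda$. Hence $\hat N/\hat\Lambda$ is an $\ell'$-group.

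Let $\mf L_1\supseteq\mf L$ be the Levi subgroup whose roots vanish on the $q\zeta$-eigenspace of $F$ in $Y(Z^\circ(\mf L))\otimes\mathbb C$. Then $r(\mf L_1)=r(\mf L)$, so (H) gives $\Omega\leqslant Z^\circ(\mf L_1)$ and $\mf L_1=\mf L$. A general vector of this eigenspace therefore defines an adapted pair $(\mf L,\mf P)$.

Let $Y$ be the corresponding variety for $[\mf G,\mf G]$, and put $C_{\mf P}:=C(Y)e$. This is a complex of modules for $\cD_0:=\cD(\Lambda,\ad\hat\Lambda)$. It is the identity component of the $\hat H/H$-graded complex of $(k\hat H,k\hat\Lambda)$-bimodules $\hat C_{\mf P}:=C(\hat H\times_HY)e$. In Brauer constructions on bimodules, subgroups of $\hat\Lambda$ act by conjugation. By (F),
\[\Br_\Omega(\hat C_{\mf P})\simeq k\hat\Lambda e,\qquad\Br_\Omega(C_{\mf P})\simeq k\Lambda e.\]

\begin{Lm}\label{hom}
Let $\mf P,\mf P'$ be adapted, with Levi complement $\mf L$. Then, as a complex of $k\hat\Lambda$-bimodules, $\mathscr M:=\Hom^\bullet_{k\hat H}(\hat C_{\mf P},\hat C_{\mf P'})$ is homotopy equivalent to $k\hat Ne$. The complexes $\hat C_{\mf P}$ and $C_{\mf P}$ are indecomposable up to homotopy, and $C_{\mf P}\simeq C_{\mf P'}$.
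\end{Lm}
\begin{proof}
Let $U$ be an $\ell$-subgroup of $\hat\Lambda\times\hat\Lambda$. By (F), $\Br_U(\mathscr M)\simeq0$ unless $U=\{(u,hu h^{-1})\mid u\in R\}$ for some $R\leqslant\hat\Lambda$ and $h\in\hat H$. In that case
\begin{equation}\label{brhom}
\Br_U(\mathscr M)\simeq\Hom^\bullet_{kC_{\hat H}(R)}\bigl(\Br_R(\hat C_{\mf P}),\Br_R(\hat C_{\mf P'}^{\,h})\bigr),
\end{equation}
where $\hat C_{\mf P'}^{\,h}$ is attached to $(\mf L,\mf P',e)^h$. Both statements are checked on permutation modules: for bisets $S,S'$ free on each side, one takes the fixed points of $U$ on $\hat H\backslash(S\times S')$.

If \eqref{brhom} is non-zero, then $\Br_R(e)\neq0$, so $R$ is abelian. The pair $(C_{\mf L}(R),C_{\mf P}(R))$ is adapted in the Levi subgroup $C_{\mf G}(R)$. The blocks in $\Br_R(e)$ have defect groups which are $\hat\Lambda$-conjugate to subgroups of $D$, so they are covered by cuspidal blocks of $C_{\mf L}(R)^F$. The same holds for the second argument. Now \eqref{brhom} is a summand of the Hom complex between the complexes induced to $C_{\mf G}(R)^F$. By Theorem~\ref{vanish}, it has cohomology only in degree $0$.

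A map of $\ell$-permutation modules which is surjective (injective) on all Brauer constructions is split surjective (injective), see \cite[\S6]{Bo}. Removing contractible summands from both ends, we get $\mathscr M\simeq H^0(\mathscr M)$.

We compute the dimension of $H^0(\mathscr M)$ as an Euler characteristic. It is $|\hat H/H|$ times the scalar square of the character of $H$ obtained by Lusztig induction from the regular character of the block $e$ of $\Lambda$. We apply the Mackey formula for Lusztig induction, which holds by \cite{BoM} and \cite{Co}, and which implies independence of the parabolic subgroup. A proper intersection $\mf L\cap{}^h\mf L$ occurring in it is the centraliser in $\mf L$ of a $q\zeta$-eigenvector. So it belongs to an adapted pair, and it contributes zero by Proposition~\ref{cusp}. The remaining terms give $\dim H^0(\mathscr M)=\dim k\hat Ne$.

For $n\in\hat N/\hat\Lambda$, the group $\Omega_n=\{(z,n^{-1}zn)\mid z\in\Omega\}$ is central in $\hat\Lambda\times\hat\Lambda$. So $\Br_{\Omega_n}H^0(\mathscr M)$ is a direct summand of $H^0(\mathscr M)$, and by \eqref{brhom} it is $k\hat\Lambda en$. These bimodules are indecomposable and pairwise non-isomorphic. Comparing dimensions gives $H^0(\mathscr M)\cong\bigoplus_nk\hat\Lambda en=k\hat Ne$.

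Homotopy classes of bimodule maps $\hat C_{\mf P}\to\hat C_{\mf P'}$ are now the $\hat\Lambda$-invariants of $H^0(\mathscr M)$. So a non-zero summand $C_1$ of $\hat C_{\mf P}$ gives a non-zero summand $\End^\bullet_{k\hat H}(C_1)$ of $k\hat Ne$. Some $\Br_{\Omega_n}$ is non-zero on it, and \eqref{brhom} gives $\Br_\Omega(C_1)\not\simeq0$. As $k\hat\Lambda e$ is indecomposable, so is $\hat C_{\mf P}$, and hence so is $C_{\mf P}$.

Finally, $\Br_\Omega$ projects $H^0(\mathscr M)$ onto a direct summand. So the identity of $k\hat\Lambda e$ lifts to maps between $\hat C_{\mf P}$ and $\hat C_{\mf P'}$ in both directions. Their degree-preserving components also lift the identity. The two composites of these components are not nilpotent, so they are invertible. Thus $C_{\mf P}\simeq C_{\mf P'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{good} for $H/Z_0$]
The group $D$ is the Sylow $\ell$-subgroup of $Z(C_{\mf G}(Q))^F$. So $A$ stabilises $D$ and $\mf L$. By conjugacy of maximal Brauer pairs, $A=A_e\cdot\ad N_H(Q)$, where $A_e$ is the stabiliser of $e$. Put $A_1=A_e\cdot\ad\hat\Lambda$. This contains $\ad N$, by the Frattini argument. The group $\cD_0$ is normal in $\cD:=\cD(N,A_1)$ with quotient $A_1/\ad\hat\Lambda$. This is an $\ell'$-group, by Lemma~\ref{local} and since $\hat N/\hat\Lambda$ is one.

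Let $a\in A_1$ be induced by the endomorphism $\sigma$ of $\mf G$. The twist of $C_{\mf P}$ by $a$ is $C_{\sigma(\mf P)}$, and $(\mf L,\sigma(\mf P))$ is adapted. So $C_{\mf P}$ is $\cD$-stable, by Lemma~\ref{hom}. Its Brauer construction $k\Lambda e$ carries a natural action of $A_1$. By Remark~\ref{tools}(a), $C_{\mf P}$ extends to a complex $X$ of $\ell$-permutation $k\cD$-modules with $\Br_\Omega(X)\simeq k\Lambda e$, equivariantly for $A_1$.

Let $\hat X$ be the induced graded complex of $(k\hat H,k\hat N)$-bimodules. It extends $\hat C_{\mf P}$. The natural map $k\hat Ne\to\End^\bullet_{k\hat H}(\hat X)$ becomes an isomorphism under $\Br_\Omega$. By translation, the same holds under every $\Br_{\Omega_n}$. By Lemma~\ref{hom} and the Krull--Schmidt theorem, it is a homotopy equivalence. This also holds over $\hat N\times\hat N$, since $\hat N/\hat\Lambda$ is an $\ell'$-group.

We now argue as in \cite[Theorem~2.1]{Ri3}. On homotopy categories of bimodules, $\hat X\otimes-$ is fully faithful, and $\hat X^\vee\otimes-$ is both its left and its right adjoint. So $\hat X\otimes_{k\hat N}\hat X^\vee$ is a direct summand of $k\hat H$. Since $\hat X$ is indecomposable and $\Br_\Omega(b)e=e$, this summand is $k\hat Hb$. Taking identity components, we see that $X$ induces a Rickard equivalence between $kHb$ and $kNe$.

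Put $M=N_H(\mf L)$ and $X_M=X\otimes_{kN}kM$. Then $M$ is $A$-stable and contains $N_H(Q)$. It is proper, for otherwise $H$ would centralise $\Omega$, and $b=e$ would be nilpotent. The complex $X_M$ carries an action of $\cD(M,A)$. It induces a Rickard equivalence between $b$ and the block $c$ of $M$ induced from $e$, which has defect group $Q$.

The fixed points of $Q$ on $Y$ form the finite set $C_H(Q)$, on which $\Omega$ acts trivially. So $\Br_Q(X)\simeq\Br_{Q\Omega}(X)\simeq\Br_Q(k\Lambda e)$, equivariantly for $A_e$. Summing the $N_H(Q)$-conjugates of the element $\Br_Q(e)$, we obtain a non-zero $A$-fixed class $\eta\in H^0\Br_Q(X_M)$. It commutes with $C_H(Q)$, so $\Br_Q(b)\Br_Q(c)\neq0$. Thus $c$ is the Brauer correspondent of $b$.

Now pass to $\bar X=X_M\otimes_{kZ_0}k$. This is an equivariant Rickard complex for $H/Z_0$ and $M/Z_0$. The $Z_0$-coinvariants of $\Br_Q(X_M)$ are a direct summand of $\Br_Q(\bar X)$. Indeed, on a permutation basis, the $Q$-stable $Z_0$-orbits are sorted by homomorphisms $Q\to Z_0$, and we take the trivial one. So $\eta$ has a non-zero $A$-fixed image $\bar\eta$.

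Let $a\in A^0$ and $v,v'$ be as in Section~\ref{EQ}, now for $H/Z_0$. Since $\bar\eta$ commutes with the normaliser of the defect group, $\theta_a(\bar\eta)=\Br_Q(v)^{-1}\Br_Q(v')\bar\eta$. The factor here is unipotent, while $\theta_a-\chi(a)$ is nilpotent up to homotopy. Hence $\chi(a)=1$.
\end{proof}

\subsection{The remaining groups}\label{others}

Here $H$ denotes the quasi-simple group itself, and we take $M=N_H(Q)$. We use the following known results.
\begin{enumerate}[(K1)]
\item Let $H$ be an alternating group or its double cover, and let $H^+$ be the corresponding symmetric group or double cover. Let $b$ have a non-trivial abelian defect group $Q$. Then $kH^+b$ and $kN_{H^+}(Q)c$ are derived equivalent by a complex of $H^+/H$-graded bimodules. For alternating groups see \cite{CR}, \cite{Ma2}. For spin blocks the complex is the composite of the superequivalences in \cite{KL} and \cite{ELV}, \cite{BrK}.
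\item Let $b$ be a block of full defect of $\SL_2(\ell^f)$. There is a tilting complex $T$ over $kHb$ such that the stable equivalence between $\End(T)$ and $kMc$, obtained by composing with restriction, preserves simple modules. It arises by successive two-term tiltings at sets of simple modules which are stable under Frobenius twist. See \cite{Ok} for the principal block and \cite{Yo} for the other one.
\item For a Brauer tree algebra, the paths starting at the exceptional vertex define a tilting complex $T$ such that $\End(T)$ is a symmetric Nakayama algebra \cite[\S4]{Ri1}. If the multiplicity is $1$, any vertex may be taken as exceptional.
\end{enumerate}

\begin{proof}[End of the proof of Theorem~\ref{good}]
If $H/Z(H)$ is alternating, its degree is at least $13$, and $\Aut(H)$ is induced by $H^+$. Let $X$ be the identity component of the complex in (K1). If $\chi\neq1$, we twist the action by the non-trivial character of $A/\ad M$. Then $\chi=1$.

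Let $H$ be of Lie type in characteristic $\ell$. Then $Q$ is a Sylow subgroup, so $H$ is a quotient of $\SL_2(\ell^f)$. The centraliser of $Q$ in $\Aut(H)$ is $\ad Q$, so $A/\ad M$ is an $\ell'$-group. Diagonal automorphisms fix all simple modules. Hence $A$ permutes the indecomposable summands of the complex $T$ in (K2).

By the classification, we are left with the covers of the sporadic groups, the Tits group and the exceptional covers. For these, $Z(H)$ and $\Out(H)$ are $\ell'$-groups, and $\ell^2\nmid|H|$ unless $H$ is the Monster and $\ell=13$, see \cite{At}. In that case the Sylow subgroups are extraspecial of order $13^3$. The subgroups of order $13^2$ are self-centralising, so they are not defect groups. Thus $|Q|=\ell$ in all cases.

The group $A$ acts on the Brauer tree of $b$ and fixes the exceptional vertex, if there is one. If there is none, the degrees at adjacent vertices are opposite and non-zero modulo $|H|_\ell$. So $A$ reverses no edge, and it fixes a vertex, which we declare exceptional. Then $A$ permutes the indecomposable summands of the complex $T$ in (K3). For a symmetric Nakayama algebra, the simple modules and their syzygies form the two boundaries of the stable Auslander--Reiten quiver. So, after shifting $T$ if necessary, the stable equivalence between $\End(T)$ and $kMc$ preserves simple modules.

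We treat the last two cases together. By Linckelmann's theorem \cite[\S4.14]{Li}, a stable equivalence of Morita type which preserves simple modules comes from a Morita equivalence. So there is a two-sided tilting complex $X_0$ with the same indecomposable summands over $kH$ as $T$, which is isomorphic to $bkHc$ in the stable category of bimodules. Any twist ${}^aX_0$, $a\in A$, has the same two properties. Hence $X_0^{-1}\otimes{}^aX_0$ is an invertible bimodule which is stably isomorphic to $kMc$, and therefore isomorphic to it. Thus $X_0$ is $A$-stable.

By Remark~\ref{tools}(a), $X_0$ extends to a complex $X$ for $\cD(M,A)$ which is stably isomorphic to $bkHc$ with its natural action. The map $\theta_a$ is natural, so $\chi(a)$ can be computed on $\Br_Q(bkHc)$. There $\theta_a$ is multiplication by the unipotent element $\Br_Q(v)^{-1}\Br_Q(v')$. So $\chi=1$.
\end{proof}

\section{Arbitrary finite groups}\label{ALL}

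We recall two reductions for a block $B$ of $G$, with defect group $D$, which covers a block $b$ of a normal subgroup $N$. By Fong and Reynolds, $B$ is Morita equivalent to a block of the stabiliser of $b$. If $b$ is $G$-stable and nilpotent, then by K\"ulshammer and Puig \cite{KP}, $B$ is Morita equivalent to a block of a central $\ell'$-extension of a group of order $|G/N|\cdot|D\cap N|$. Both equivalences are basic. So they preserve defect groups, and they induce Morita equivalences between the Brauer correspondents \cite{PZ}.

\begin{Thm}\label{main}
Let $G$ be a finite group and $k$ an algebraically closed field of characteristic $\ell\geqslant13$. Let $B$ be a block of $kG$ with abelian defect group $D$, and let $B'$ be its Brauer correspondent in $N_G(D)$. Then $D^b(kGB)$ and $D^b(kN_G(D)B')$ are equivalent as $k$-linear triangulated categories.
\end{Thm}
\begin{proof}
Take a counterexample with $|G:Z|$ minimal, where $Z=O_{\ell'}(Z(G))$. By the first reduction, every block of a normal subgroup covered by $B$ is $G$-stable. By the second, if such a block of $N\geqslant Z$ is nilpotent, then $N=(D\cap N)\times Z$. In particular $O_{\ell'}(G)=Z$.

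Let $H=H_1\cdots H_r$ be the product of the components of $G$. If $H=1$, the generalised Fitting subgroup is $O_\ell(G)\times Z$. It is centralised by $D$, so it contains $D$. Then $D$ is normal and $B=B'$. Hence $r\geqslant1$.

Let $b=b_1\cdots b_r$ be the block of $H$ covered by $B$. It has defect group $Q=D\cap H=Q_1\cdots Q_r$, where $Q_i=D\cap H_i$ is a defect group of $b_i$. No $b_i$ is nilpotent, as we see by taking for $N$ the product of $Z$ and the conjugates of $H_i$. So $Q_i$ is not central in $H_i$. Therefore $C_G(Q)$ lies in $G_0:=\bigcap_iN_G(H_i)$, and in particular $D\leqslant G_0$.

Let $A_i$ be the image of $N_G(Q)\cap N_G(H_i)$ in $\Aut(H_i)$. We claim that it is admissible. We use the following fact: if a stable block of a normal subgroup is covered by a unique block, then a defect group of the latter maps onto a Sylow $\ell$-subgroup of the quotient. Since $C_G(D)\leqslant G_0$, this applies to $G_0\trianglelefteq G$. So $G/G_0$ is an $\ell'$-group. The group $G_0/HC_G(H)$ embeds in $\prod_i\Out(H_i)$, so it is solvable. Apply the same fact to each chief factor of $G$ in this section which is an $\ell$-group. We find that $D$ maps onto a Sylow $\ell$-subgroup of $G/HC_G(H)$. As $D$ centralises $Q_i$, the claim follows.

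By Theorem~\ref{good}, $b_i$ is $A_i$-good, with a subgroup $M_i$ and a complex $X_i$, say. We choose these for one $i$ in each $N_G(Q)$-orbit, and define the others by conjugation. Then $N_G(Q)$ acts on $X_1\otimes_k\dots\otimes_kX_r$ by tensor induction, with the usual signs. We apply Remark~\ref{tools}(b) to the kernel of $H_1\times\dots\times H_r\to H$. This gives a two-sided tilting complex $X$ for $b$ and its Brauer correspondent in $M=M_1\cdots M_r\neq H$. It carries an action of $\cD(M,A)$, where $A$ is the image of $N_G(Q)$ in $\Aut(H)$.

Let $a\in A^0$. It centralises $Q$, so it stabilises each $H_i$. As a $kH_i$-bimodule, $kHb$ is a direct sum of copies of $kH_ib_i$. By the Krull--Schmidt theorem, $a$ is inner on $kH_ib_i$, and likewise on the corresponding block of $M_i$. So we may take for $v$ and $v'$ the products of the units chosen for the factors. Then $\theta_a$ is the tensor product of the corresponding maps on the $X_i$, and $\chi(a)=1$. Thus $b$ is $A$-good.

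By Proposition~\ref{lift}, $B$ is derived equivalent to its Brauer correspondent in a proper subgroup $G_1\geqslant N_G(D)$. Since $Z\leqslant G_1$, minimality shows that this block is derived equivalent to $B'$. This is a contradiction.
\end{proof}

\begin{Rem}
For $\ell=11$, only the discussion of the sporadic groups changes. The orders divisible by $11^2$ are those of $J_4$ and the Monster. The Sylow $11$-subgroups of $J_4$ are non-abelian and intersect trivially. Those of the Monster are self-centralising of order $11^2$, and the Monster has no outer automorphisms. So Theorem~\ref{main} holds for $\ell=11$ if and only if it holds for the principal $11$-block of the Monster.
\end{Rem}

\end{document}
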